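\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{q}[prop]{Question}

\begin{document}
\title[Constant scalar curvature on Fano and ruled surfaces]{A finite valuative criterion for constant scalar curvature on Fano and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper takes up the existence problem on Fano surfaces studied by Chen and He \cite{CH}. They obtained extremal metrics on toric Fano surfaces as limits of the Calabi flow, by bounding the Sobolev constant and then excluding bubbles. For K\"ahler metrics of constant scalar curvature (cscK) in a class $c_1(L)$, this kind of Sobolev bound, which goes back to Tian, requires $L$ to lie in the \emph{controlled cone}
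\begin{equation}\label{cone}
K_X\cdot L<0,\qquad K_X^2>\frac23\,\frac{(K_X\cdot L)^2}{L^2}.
\end{equation}
One would like to know what obstructs a cscK metric when there is no symmetry and the second inequality fails.

Two cases are now well understood. Donaldson \cite{D02,D09} settled toric surfaces. Inside the cone \eqref{cone}, existence is decided by test configurations with normal central fibre \cite{LWZ,NC}, and \cite{NC} reports that the constant $2/3$ is sharp for this statement. For arbitrary polarized manifolds, the work of Chen--Cheng \cite{CC}, C.~Li \cite{Li}, Boucksom--Jonsson \cite{BJ25}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr} characterizes existence either by a uniform inequality, or by a strict inequality on a completion of the space of test configurations. These theorems do not describe the obstruction in the borderline case, and J.~Liu \cite{Liu} has shown that it need not be a test configuration. When $L=-K_X$, the obstruction is a single quasi-monomial valuation \cite{BlJ,Xu}.

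We prove that on every surface with $K_X\cdot L<0$ there is an obstruction consisting of finitely many quasi-monomial valuations whenever there is no cscK metric. Neither symmetry nor a Sobolev bound is needed.

A valuation on a surface is \emph{quasi-monomial} if it is monomial, with nonnegative real weights, in local coordinates on some blowup. The trivial valuation $v_{\rm triv}$ is included. We call a probability measure $\mu=\sum_{a=1}^N m_a\delta_{v_a}$ \emph{finite} if the $v_a$ are quasi-monomial. For $t\in\R^N$, let $S_L(t)$ be the limit of $k^{-1}$ times the mean jumping number of the filtration $\eta\mapsto\min_a(v_a(\eta)+kt_a)$ of $H^0(X,kL)$. Following \cite{BJ23}, put
\[
\|\mu\|_L=\sup_t\Big(S_L(t)-\sum m_at_a\Big),\qquad
\beta(\mu)=\sum m_aA_X(v_a)+\frac{d}{d\epsilon}\Big|_{\epsilon=0}\|\mu\|_{L+\epsilon K_X},
\]
where $A_X$ is the log discrepancy. For $N=1$ this is the invariant of Dervan--Legendre \cite{DL}, which extends that of Fujita and Li. A \emph{product valuation} is the weight valuation $v_\xi$ of a real cocharacter $\xi$ of a torus acting on $(X,L)$; we allow $\xi=0$.

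\begin{theo}\label{main}
Let $(X,L)$ be a smooth polarized complex surface with $K_X\cdot L<0$. Then $c_1(L)$ contains a cscK metric if and only if $\beta(\mu)\ge0$ for every finite measure $\mu$, with equality only when $\mu$ is the Dirac mass at a product valuation.
\end{theo}

The hypothesis says that the total scalar curvature is positive. It holds for every polarization of a Fano surface. The non-toric Fano surfaces have finite automorphism groups, so we obtain:

\begin{cor}
Let $L$ be any ample line bundle on a del Pezzo surface of degree at most five. Then $c_1(L)$ contains a cscK metric if and only if $\beta(\mu)>0$ for every finite measure $\mu\ne\delta_{v_{\rm triv}}$.
\end{cor}

The content of Theorem \ref{main} is a regularity theorem for minimizers of the non-Archimedean Mabuchi functional. We slice a minimizer into a path of nef classes on blowups of $X$. Positivity of the scalar curvature forces the path to be supported on a forest of curves. Each edge of the forest carries a convex function of two variables, and we show that these functions can be taken to have finitely many creases.

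\begin{rmk}
On a toric surface the invariant finite measures correspond to piecewise linear convex functions with real coefficients. Donaldson's analysis of minimizing convex functions in \cite{D02}, including the special role of parallelograms, is the model for Section 4. The slicing in Section 2 follows Ross--Thomas \cite{RT}, Ross--Witt Nystr\"om \cite{RW}, Xia \cite{Xia} and Hattori \cite{Ha}. Potential theory on dual graphs is in the spirit of Favre--Jonsson \cite{FJ}. We do not prove that the valuations and masses can be taken rational, so Theorem \ref{main} does not assert that classical K-polystability suffices.
\end{rmk}

\section{Slices}
In this section we express the Mabuchi functional through intersection numbers on blowups of $X$. We write
\[
V=L^2,\qquad s=-2K_X\cdot L/V>0,
\]
and we omit pullbacks from the notation.

Let $\cE^1$ be the space of non-Archimedean $L$-psh functions of finite energy \cite{BJ22}. These are functions on valuations, and $\sup\phi=\phi(v_{\rm triv})$. Put $E(\phi)=(L,\phi)^3/3V$ and $E_H(\phi)=H\cdot(L,\phi)^2/V$. The Mabuchi functional is
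\[
M(\phi)=\int A_X\,\MA(\phi)+E_{K_X}(\phi)+sE(\phi).
\]
We quote the following results of Boucksom and Jonsson.

\begin{prop}[\cite{BJ22,BJ23,BJ25}]\label{BJ}
\mbox{}
\begin{enumerate}
\item $\MA$ is a homeomorphism, for the strong topologies, from $\cE^1/\R$ to the probability measures of finite energy. One has $\MA(\phi)=\mu$ if and only if $\phi$ maximizes $E(\phi)-\int\phi\,d\mu$.
\item $E$ and $E_H$ are strongly continuous, $M$ is strongly lower semicontinuous, and $M(\phi)=\beta(\MA(\phi))$. Decreasing sequences with limit in $\cE^1$ converge strongly.
\item Every measure of finite energy is a strong limit of finitely supported measures on divisorial valuations, with convergence of $\int A_X\,d\mu$.
\item $c_1(L)$ contains a cscK metric if and only if $M\ge0$ on $\cE^1$, with equality only when $\MA(\phi)$ is the Dirac mass at a product valuation.
\end{enumerate}
\end{prop}

Given quasi-monomial $v_1,\dots,v_N$ and real numbers $t_a$, their \emph{envelope} is the largest psh function with $\phi\le0$ and $\phi(v_a)\le-t_a$. Its energy is a concave function of the prescribed bounds. Applying (1) to a supergradient of this function shows that $\MA(\phi)$ is carried by $v_{\rm triv},v_1,\dots,v_N$, and that the mass of $v_a$ is $-\partial E/\partial t_a$.

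A \emph{model} $Y\to X$ is a composition of point blowups. A \emph{pair} $(Y,B)$ is a model with a reduced simple normal crossing divisor $B$ containing all the exceptional curves. A b-divisor $D$ assigns a coefficient $D(C)$ to each prime divisor $C$ over $X$. We allow its trace $D_X$ to be a countable sum of finite degree. Its trace on a model is $D_Y=D_X+\sum m_q\bar E_q$, where $\bar E_q$ is the total transform of the exceptional curve of the point $q$.

We call $D$ \emph{admissible} if $D\ge0$ and $P=L-D$ is nef on every model. Then $m_q\ge0$ and $P^2=P_X^2-\sum m_q^2\ge0$. The Hodge index theorem holds for classes with square summable $m_q$ \cite{BFJ}. In particular, for admissible $D\le D'$,
\begin{equation}\label{strict}
P^2>0\ \text{ and }\ D\ne D'\quad\Longrightarrow\quad P'^2<P^2 .
\end{equation}
Define
\[
\Lambda(D)=\sup_{(Y,B)}P\cdot(K_Y+B),\qquad \Psi(D)=\Lambda(D)+\frac s2P^2,
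\]
where the supremum is over the pairs whose non-exceptional components $C$ have $D(C)>0$. Put $\Per(D)=\Lambda(D)-K_X\cdot P$. Then $\Per(D)\ge\sum m_q$, and
\begin{equation}\label{psi}
\Psi(D)=\Per(D)-K_X\cdot D-\tfrac s2(V-P^2).
\end{equation}

\begin{defi}
A \emph{path} is a family $(D_\tau)_{\tau>0}$ of admissible b-divisors whose coefficients are convex in $\tau$, such that $L\cdot D_\tau$, $V-P_\tau^2$ and $\Per(D_\tau)$ are integrable. We put $\cF(D)=\int_0^\infty\Psi(D_\tau)\,d\tau$.
\end{defi}

The coefficients of a path decrease to zero, the limit $D_0$ is admissible, and $P_\tau^2>0$ for $\tau>0$ by concavity. We refer to $\tau$ as time. The \emph{slices} of $\phi\in\cE^1$ with $\sup\phi=0$ are given by the Legendre transform
\[
D_\tau(v)=\sup_{r>0}\frac{-\phi(rv)-\tau}{r},\qquad -\phi(v)=\inf_{\tau>0}\,(\tau+D_\tau(v)).
\]

\begin{lemma}\label{slices}
The slices are admissible, and
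\[
E(\phi)=-\frac1V\int_0^\infty(V-P_\tau^2)\,d\tau,\qquad E_H(\phi)=-\frac2V\int_0^\infty H\cdot D_\tau\,d\tau .
\]
If $\phi$ is an envelope with all $v_a$ divisorial, then $\frac V2M(\phi)=\cF(D)$.
\end{lemma}
\begin{proof}
If $\phi$ comes from an ample test configuration, then $D_\tau$ is the asymptotic base divisor of its filtration at level $-\tau$, and $P_\tau^2$ is the volume of that level. The first formula is then the description of the Duistermaat--Heckman measure in \cite{BHJ}. The second is the same formula on a general very ample curve, extended linearly in $H$. A general $\phi$ is a decreasing limit of such functions. The slices increase along the sequence, and monotone convergence applies.

Now let $\phi$ be an envelope, with $v_a=w_a\,{\rm ord}_{E_a}$. Then $P_\tau$ is the positive part of the Zariski decomposition of $L-\sum x_E(\tau)E$, where $x_E(\tau)=\max_{E_a=E}(t_a-\tau)_+/w_a$. Let $I_a$ be the interval on which this maximum is positive and is attained by $a$. Differentiating the volume, we find that the mass of $v_a$ is $\frac{2}{Vw_a}\int_{I_a}P_\tau\cdot E_a\,d\tau$. All other curves that enter $\Per(D_\tau)$ are orthogonal to $P_\tau$. Hence $\frac V2\int A_X\MA(\phi)=\int\Per(D_\tau)\,d\tau$, and \eqref{psi} gives the claim.
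\end{proof}

\begin{lemma}\label{zero}
Suppose that $M\ge0$ on $\cE^1$, and that $M(\phi)=0=\sup\phi$. Then the slices of $\phi$ form a path, and $\int_0^c\Psi(D_\tau)\,d\tau\le0$ for all $0<c\le\infty$.
\end{lemma}
\begin{proof}
By Proposition \ref{BJ} there are divisorial envelopes $\phi_j\to\phi$ with $\sup\phi_j=0$ and $M(\phi_j)\to0$. The shifted slices $D^j_{\tau+c}$ also belong to a divisorial envelope. Therefore $\int_0^c\Psi(D^j_\tau)\,d\tau\le\frac V2M(\phi_j)$.

The coefficients of $D^j_\tau$ converge to those of $D_\tau$, and $\int L\cdot D_\tau^j\,d\tau\to\int L\cdot D_\tau\,d\tau$. By Scheff\'e's lemma, $\sum_{C\subset X}|D^j_\tau(C)-D_\tau(C)|\,L\cdot C$ tends to zero in $L^1$. After passing to a subsequence, $P^j_\tau\to P_\tau$ on each model for almost every $\tau$. At these times
\[
\liminf\Per(D^j_\tau)\ge\Per(D_\tau),\qquad \limsup\,(P_\tau^j)^2\le P_\tau^2 .
\]
Since $E(\phi_j)\to E(\phi)$, the last two terms of \eqref{psi} converge in $L^1$. We apply Fatou's lemma to the first term.
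\end{proof}

Next we describe the b-divisors carried by one pair $(Y,B)$, where $B=\sum E_i$. Its dual graph $\Gamma$ is a set of valuations: the point $t\in[0,1]$ of an edge is the monomial valuation with weights $(1-t,t)$. Let $u\ge0$ be continuous on $\Gamma$ and concave on each edge, and extend it homogeneously to the cone over $\Gamma$. Composing $u$ with the retraction onto this cone gives a \emph{toroidal} b-divisor, also denoted by $u$. For toroidal $h$ we have $(L-u)\cdot h=\int h\,d\nu_u$, where $\nu_u=-u''$ on the open edges and
\[
\nu_u(\{i\})=L\cdot E_i-(B\cdot E_i)\,u(i)-\sum_{e\ni i}\partial_eu(i).
\]
Here $\partial_eu(i)$ is the outgoing slope along $e$.

We call $u$ \emph{superharmonic} if $\nu_u\ge0$. This property is preserved by minima and by convex combinations. If $u$ is superharmonic and $u\le u^+$, with $u^+$ toroidal and admissible, then $u$ is admissible, because curves outside $B$ meet $u^+-u$ nonnegatively. The points of $\supp\nu_u\cap\{u>0\}$ are called \emph{active}. Blowing up a node is crepant for $K_Y+B$, so
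\begin{equation}\label{lambda}
\Lambda(u)=L\cdot(K_Y+B)-\sum_iu(i)\,(K_Y+B)\cdot E_i-\sum_{u(i)=0}\nu_u(\{i\}).
\end{equation}

\begin{lemma}\label{dom}
Let $u$ be admissible with $P^2>0$. A superharmonic function $u'$ which is at least $u$ at the active points of $u$ is at least $u$ everywhere.
\end{lemma}
\begin{proof}
Put $Z=u-\min(u,u')$. Then $P\cdot Z=0$, and $Z^2=(P+Z)\cdot Z\ge0$ because $P+Z$ is nef. The Hodge index theorem gives $Z=0$.
\end{proof}

\begin{lemma}\label{toroidal}
Every toroidal path $(u_\tau)$ consists of the slices of some $\phi_u\in\cE^1$, and $\frac V2M(\phi_u)\le\cF(u)$.
\end{lemma}
\begin{proof}
Enumerate the rational points $v_a$ of the cone over $\Gamma$, and put $t_a=\inf_\tau(\tau+u_\tau(v_a))$. The envelopes of the first $k$ constraints decrease to a function $\phi_u$. Their slices $u^k_\tau$ are toroidal and increase to $u_\tau$, so $\phi_u\in\cE^1$. By \eqref{lambda} we have $\Psi(u^k_\tau)\to\Psi(u_\tau)$ and $\Psi(u^k_\tau)\le\Psi(u_\tau)+C\max u_\tau$. Moreover $\max u_\tau\le C(L\cdot u_\tau+\Per(u_\tau))$, which is integrable. The claim follows from Fatou's lemma, Lemma \ref{slices} and the semicontinuity of $M$.
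\end{proof}

\section{Rule Out Cycles and Small Clusters}
From now on we assume that $M\ge0$ on $\cE^1$, and $(D_\tau)$ is the path of a function $\phi$ with $M(\phi)=0=\sup\phi$. In this section we find the graph that carries this path. Let $\cC$ be the countable set of curves $C\subset X$ with $D_0(C)>0$.

\begin{lemma}\label{forest}
\mbox{}
\begin{enumerate}
\item If the non-exceptional components of $B$ lie in $\cC$, then $K_Y+B$ is not pseudoeffective.
\item The graph of any pair with $K_Y+B$ not pseudoeffective is a forest.
\item If $\cC$ is infinite, then on some model all but finitely many curves of $\cC$ are fibres $F$ of a $\PP^1$-fibration. Exactly one curve which is exceptional or in $\cC$ is horizontal, and it is a section. Moreover $P_0\cdot F=0$, and each $D_\tau$ with $\tau>0$ contains only finitely many fibres.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{zero} there are $\tau_k\to0$ with $\Psi(D_{\tau_k})\le0$. Since $s>0$, for large $k$ we have
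\begin{equation}\label{neg}
P_{\tau_k}\cdot(K_Y+B)\le-\tfrac s2P_{\tau_k}^2<0 .
\end{equation}
This proves (1).

Suppose that $K_Y+B$ is not pseudoeffective, and that $Y\setminus B$ dominates, with connected general fibre, a curve of nonnegative logarithmic Kodaira dimension. By Kawamata's addition theorem \cite{Ka} the general fibre has logarithmic Kodaira dimension $-\infty$. So it is $\PP^1$ or $\mathbb A^1$; that is, $B\cdot F\le1$. If $X$ is irrational, this applies to its ruling and gives (2). If $X$ is rational, a cycle in $B$ would give a section of $K_Y+B$, because $H^1(K_Y)=0$. This proves (2).

If $X$ is rational and $\cC$ is infinite, then some $Y\setminus B$ has a nonconstant map to $\mathbb C^*$. The previous paragraph applies to its Stein factorization, for this $B$ and for every larger one. In both cases we get a fibration with at most one horizontal curve, which is a section. Adding $n$ fibres to $B$ in \eqref{neg} and letting $n\to\infty$ gives $P_0\cdot F=0$, so the section does occur. Finally, for $\tau>0$ each fibre in $D_\tau$ contributes $P_\tau\cdot F>0$ to $\Per(D_\tau)$, which is finite almost everywhere.
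\end{proof}

Choose a pair $(Y_0,B_0)$ whose non-exceptional components are the curves of $\cC$, except possibly for some smooth fibres. We call these \emph{tail fibres}. Let $(Y_n,B_n)$ be an increasing sequence of pairs over it which exhausts $\cC$ and the points with $m_q\not\equiv0$. We require $B_n$ to contain every tail fibre that has been blown up. Let $u^n_\tau$ be the part of $D_{\tau,Y_n}$ supported on $B_n$. The omitted fibres are nef and are negative on $K_{Y_n}+B_n$. So $u^n$ is a path, and
\begin{equation}\label{trace}
\Lambda(u^n_\tau)\le\Lambda(D_\tau),\qquad (L-u^n_\tau)^2\searrow P_\tau^2 .
\end{equation}
The same construction applies to any path whose curves lie in $\cC$. By Lemma \ref{toroidal} every such path has $\cF\ge0$. In particular $\cF(D)=0$, and $D$ is a minimizer.

Let $p$ be a smooth point of $B_0$, lying on the component $E$. The \emph{page} at $p$ is an edge joining $E$ to a new leaf. The leaf is the tail fibre through $p$ if there is one, and otherwise it is the exceptional curve of $p$. The \emph{width} $\theta_p(\tau)$ is the sum of the $m_q$ over $p$ and the points of $E$ infinitely near to $p$, plus the coefficient of the tail fibre if there is one. Nefness on the strict transforms of $E$ gives
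\begin{equation}\label{width}
\sum_{p\in E}\theta_p(\tau)<\infty\qquad(\tau\ge0).
\end{equation}

\begin{prop}\label{pages}
For a suitable choice of $(Y_0,B_0)$, the path $D$ is toroidal on the forest obtained from the graph of $B_0$ by attaching countably many pages. Each of these pages has $\theta_p(\tau)\ge1/s$ for some $\tau>0$.
\end{prop}
\begin{proof}
For $\tau<\tau'$ the difference $Z=P_{\tau'}-P_\tau$ is effective, so $-Z^2\le P_{\tau'}^2-P_\tau^2$. The functions $L\cdot P_\tau$ and $P_\tau^2$ are monotone and bounded. It follows that the vectors $(m_q(\tau))_q$ form a totally bounded subset of $\ell^2$. We can therefore choose $Y_0$ so that $m_q(\tau)<1/s$ for all $\tau$ and all points $q$ on or over $Y_0$. By Lemma \ref{forest}(3) we can also arrange that $P_\tau\cdot F<1/s$ whenever $D_\tau$ contains a tail fibre.

Let $p$ be a point on or over $Y_0$ which is not a node of the total transform of $B_0$ and the tail fibres. Suppose that $m_p\not\equiv0$. Setting $m_q=0$ for $p$ and all points $q$ infinitely near to it gives another path $D'$, and
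\begin{equation}\label{gain}
\Psi(D_\tau)-\Psi(D'_\tau)\ge\sum_q(2-r_q)m_q-\frac s2\sum_qm_q^2 .
\end{equation}
Here $r_q\le2$ is the number of curves through $q$ which are exceptional over $X$ or occur in $D_\tau$.

Divide the points $q$ into clusters, each consisting of a point $q'$ with $r_{q'}\le1$ and the nodes that arise from it by blowing up $q'$ and then only nodes. If $r_{q'}=0$, the cluster is $\{q'\}$. If $r_{q'}=1$, let $a$ be the sum of the multiplicities of the cluster along the curve through $q'$. The Newton polygon of the cluster meets the axes at $m_{q'}$ and $a$, so the cluster has $\sum m_q^2\le m_{q'}a$. If the curve is exceptional over $Y_0$ or is a tail fibre, then $a<1/s$ by nefness. Hence each nonzero cluster contributes positively to \eqref{gain}, unless $q'=p$ is a point of $B_0$ and $a\ge2/s$. Since $\cF(D')\ge\cF(D)$, this exception must occur at some time. So $D$ is toroidal on the forest described, and the pages with exceptional leaves have the required width.

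Finally let $F$ be a tail fibre, and remove its whole page from $D$. Put $h=P_\tau\cdot F$ if $D_\tau(F)>0$, and let $h$ be the sum of the $m_q$ along $F$ otherwise. The removal lowers $\Lambda$ by at least $h$, and it raises $\frac12P^2$ by at most $h\theta_p$. So $\theta_p\ge1/s$ at some time.
\end{proof}

\section{Newton Polygons}
In this section we study the minimizer along one edge. We write $D_\tau=u_\tau$, a function on a forest $\Gamma$. We fix an admissible toroidal \emph{ceiling} $u^+\ge u_0$; until Lemma \ref{top} it is $u_0$ itself. An \emph{epoch} is an open interval of times on which the component $T$ of $\{u_\tau>0\}$ under consideration does not change.

Fix an edge $e$ with vertices $1,2$, and identify its cone with the quadrant $\R_+^2$. Let $\Gamma_k$ be the component of $\Gamma\setminus e^\circ$ containing $k$. Everything said about side $1$ applies symmetrically to side $2$. We choose the pairs $(Y_n,B_n)$ so that the node of $e$ is not blown up, and we redefine $u^n$ to be equal to $u$ on $e$. Then \eqref{trace} still holds, and $u^n$ is linear on all the other edges.

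The \emph{Newton polygon} of a superharmonic function $u$ is
\[
N(u)=\{z\in\R^2:\langle v,z\rangle\ge u(v)\text{ for all }v\in\R_+^2\}.
\]
Its boundary consists of a vertical half-line, a convex \emph{arc}, and a horizontal half-line. The arc joins two corners $c_1$ and $c_2$, where $c_1=(u(1),\,u(1)+\partial_eu(1))$. The measure $\nu_u$ on $e^\circ$ records the length of the arc in each normal direction.

Suppose that $u\le u^+$ is linear on the edges of a finite $\Gamma_1$. For $u(1)\le x\le u^+(1)$, let $u^x$ be the least function on $\Gamma_1$ which is at least $u$, equals $x$ at the vertex $1$, and is superharmonic elsewhere. It solves a linear program, so it is convex, nondecreasing and piecewise linear in $x$. We view it as a divisor. For $u=0$ we denote it by $U^x$, and we put
\[
b_1(x)=(L-U^x)\cdot E_1,\qquad \partial_1=\{(x,b_1(x)):0\le x\le u^+(1)\}.
\]
The function $b_1$ is concave and piecewise linear, and it does not change when $(Y_n,B_n)$ is enlarged.

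Since $u_\tau\ge U^{u_\tau(1)}$, the corner $c_1$ lies on or below $\partial_1$. Suppose that $1\in T$. We call side $1$ \emph{free} if $T\cap\Gamma_1$ has no active point. This holds if and only if $c_1\in\partial_1$. Indeed, if the side is free, Lemma \ref{dom} gives $u_\tau=U^{u_\tau(1)}$ on $T\cap\Gamma_1$. Conversely, if $c_1\in\partial_1$, the difference of these two functions vanishes at the vertex $1$ together with its slopes. This vanishing propagates through $T\cap\Gamma_1$ by superharmonicity.

A vertex outside $T$ but adjacent to it has positive mass during an epoch, because its mass is concave in $\tau$ and is positive for large $\tau$. Consequently, the corners at the free times of one epoch lie in the interior of a single linear piece of $\partial_1$.

Let $\chi(x)$ be the derivative along $u^x$ of the terms of \eqref{lambda} that belong to $\Gamma_1$.

\begin{lemma}\label{chi}
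On an interval of linearity of $u^x$, either $\chi\le0$, or $u^x=U^x$ on the component of its support containing $1$. In the second case, if $\chi>0$ then $\chi\,dx$ is the lattice length of $\partial_1$.
\end{lemma}
\begin{proof}
Write $du^x/dx=Z=E_1+Z'$. As in the Zariski decomposition, minimality shows that the support of $Z'$ is negative definite and orthogonal to $Z$. We have $\chi=-(K_Y+B^x)\cdot Z$, where $B^x$ consists of $E_2$ and the support of $u^x$. Contract $Z'$ and apply adjunction to $E_1$. This gives
\[
\chi=1-2g(E_1)-\sum_pd_p,
\]
where $d_p\ge0$ are the coefficients of the different at the points $p$ other than $E_1\cap E_2$. If $d_p<1$, the contracted pair is plt at $p$. Then $E_1$ is the only branch of $B^x$ at $p$, the point is a cyclic quotient singularity of some order $n_p$, and $d_p=1-1/n_p$ \cite[Chapter 3]{Ko}.

So if $\chi>0$, no other component of the support of $u^x$ meets $Z$. Negative definiteness then gives $u^x=U^x$ on the support of $Z$. Also at most one $n_p$ exceeds $1$, and $\chi=1/n$ with $n=\max n_p$. The slope $b_1'=-Z\cdot E_1$ has denominator exactly $n$, which proves the last assertion.
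\end{proof}

We call \emph{good} the linear pieces of $\partial_1$ and $\partial_2$ on which $\chi>0$ for $U^x$, and also the segments of the axes between the origin and $\partial_1,\partial_2$. Let $\sigma$ be the lattice length on the good segments. Define
\[
f(z)=\inf\{\tau>0:z\in N(u_\tau)\}.
\]
This function is convex and nonincreasing in each variable. Let $\gamma_\tau$ be the part of $\partial N(u_\tau)$ that runs from $\partial_1$ to $\partial_2$; if $u_\tau(k)=0$, it ends instead at the corner $c_k$, which lies on an axis. Let $\Delta$ be the closure of the union of the $\gamma_\tau$. It is locally convex away from $\gamma_0$.

If $f$ has a supporting affine function $l_v=t-\langle v,\cdot\rangle$ at $z$, we call $v$ a \emph{slope} of $f$ at $z$. For $v$ in the open quadrant, the \emph{cell} $K_v=\{f=l_v\}$ is compact and convex. Each of its points lies on the arc of its level, so $K_v\subset\Delta$. A \emph{chord} is a cell which is a segment with relative interior in the interior of $\Delta$. By convexity, no cell crosses a chord.

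\begin{lemma}\label{raise}
Let $g$ be the maximum of a compact family of functions $t-\langle v,\cdot\rangle$ with $v$ in the open quadrant. Let $\tau_0\ge0$, and suppose that $g\le\tau_0$ on $N(u^+)$. For $\tau>\tau_0$ let $\tilde u^n_\tau$ be the least superharmonic function above $u^n_\tau$ with $g\le\tau$ on $N(\tilde u^n_\tau)$. Let $\tilde P_\tau$ be the decreasing limit of $L-\tilde u^n_\tau$. Then
\[
\frac s2\int_{\tau_0}^\infty(P_\tau^2-\tilde P_\tau^2)\,d\tau\le\int(g-f)_+\,d\sigma-\int_0^{\tau_0}\Psi(u_\tau)\,d\tau .
\]
\end{lemma}
\begin{proof}
Fix $n$ and $\tau$, write $u$ and $\tilde u$ for the two functions, and suppose that they differ. On $\Gamma_1$ we have $\tilde u=u^{\tilde u(1)}$. The terms of \eqref{lambda} on this side increase by $\int\chi\,dx$. If $u(1)=0$, we must add the distance that $c_1$ moves up the axis before the mass at the vertex $1$ is exhausted. By Lemma \ref{chi}, the total is at most the $\sigma$-measure of the points $z$ passed in this process, either on the axis or on $\partial_1$ where $\chi>0$.

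Such a point $z$ lies in $N(u)$. For $z\in\partial_1$ this holds because $b_1$ is concave and the points of $\partial_1$ over $u(1)$ and $u^+(1)$ lie in $N(u)$. We claim that $g(z)>\tau$, unless $z$ is the corner $\tilde c_1$ of $N(\tilde u)$. Suppose not. Add to $N(\tilde u)$ a point close to $\tilde c_1$ on the segment from $\tilde c_1$ to $z$. On $\Gamma_1$, replace $\tilde u$ by the corresponding convex combination of $\tilde u$ and $u^{z_1}$. The arc of $\tilde u$ is not a point, by Lemma \ref{dom}, so the other corner does not move. We obtain a smaller function with all the defining properties of $\tilde u$, which is impossible.

Adding the contributions of the two sides gives
\[
\Lambda(\tilde u)-\Lambda(u)\le\sigma\{f\le\tau<g\}.
\]
The family $\tilde u^n_{\tau_0+\tau}$ is a path, since it is convex in $\tau$ and lies below $u^+$. So its $\cF$ is nonnegative. We integrate in $\tau$, let $n\to\infty$, and use \eqref{trace} and $\cF(u)=0$.
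\end{proof}

\begin{lemma}\label{cut}
\mbox{}
\begin{enumerate}
\item Every extreme point of a cell at which $f>0$ lies in $\supp\sigma$.
\item Let $\cA$ be a countable union of compact subsets of the open quadrant, and let $K=\bigcup_{v\in\cA}K_v$. Suppose that $f>0$ on $K$, or that $u^+>u_0$ on $e^\circ$, or that $\Psi(u_\tau)\to0$ as $\tau\to0$. Then every affine function $l$ satisfies
\begin{equation}\label{fut}
s\int_Kl_+\,dz\le\int_Kl_+\,d\sigma .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extreme points are limits of exposed points. So suppose that $z\notin\supp\sigma$ is an exposed point of $K_v$ with $f(z)>0$. A small perturbation $g$ of $l_v$ exceeds $f$ at $z$, and exceeds it only in a small neighbourhood of $z$. With $\tau_0=0$, the right side in Lemma \ref{raise} vanishes. The left side is positive by \eqref{strict}, a contradiction.

(2) We may assume that $\cA$ is compact. Take $g=\max_{v\in\cA}l_v+\epsilon l$. Then $g\le f+C\epsilon$, so $\tilde u^n_\tau\le u_{\tau-C\epsilon}$ for $\tau>C\epsilon$. We use $\tau_0=0$ in the first two cases and $\tau_0=C\epsilon$ in the third. The right side in Lemma \ref{raise} is $\epsilon\int_Kl_+\,d\sigma+o(\epsilon)$.

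For the left side, interpolate linearly between $u=u_\tau^n$ and $\tilde u=\tilde u^n_\tau$, and let $\nu_t$ be the intermediate measures. The decrease of $\frac12P^2$ is
\begin{equation}\label{swept}
\int_0^1\!\!\int(\tilde u-u)\,d\nu_t\,dt .
\end{equation}
The integrand is nonnegative, and the contribution of $e^\circ$ is the area swept by the arcs. The swept region contains every $z\in N(u)\setminus N(\tilde u)$ with $z_k>\tilde u(k)$ for $k=1,2$. At almost every $z\in K$ the function $f$ is positive and differentiable, and hence $z_k>u_{f(z)}(k)$. For small $\epsilon$, such a point is swept at all times between $f(z)$ and $f(z)+\epsilon l_+(z)$. Fatou's lemma gives \eqref{fut}.
\end{proof}

\begin{lemma}\label{quad}
Let $Q\subset\Delta\cap\{f>0\}$ be bounded by two chords and two segments $\ell,\ell'$, each of which lies in the interior of a good segment. We allow $\ell'$ to be a point. Assume one of the following.
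\begin{enumerate}
\item[(i)] All slopes of $f$ in the interior of $Q$ lie in the open quadrant.
\item[(ii)] These slopes lie in the open quadrant or on the ray of the vertex $1$, and $\ell\subset\partial_1$. The times in $f(Q)$ lie in one epoch, and at these times $T\cap\Gamma_1$ has no active point other than $1$.
\end{enumerate}
Then $Q$ is a parallelogram, and $\sigma(\ell\cup\ell')=s\,|Q|$.
\end{lemma}
\begin{proof}
\emph{Step 1: \eqref{fut} holds with $K=Q$.} A cell that meets the interior of $Q$ lies in $Q$. So in case (i) this follows from Lemma \ref{cut}.

In case (ii) the perturbed slopes may leave the quadrant, and we extend the plane across the vertex $1$. Since $\ell$ is good, at most one of the numbers $n_p$ in the proof of Lemma \ref{chi} exceeds $1$. Let $e'\ne e$ be an edge at the vertex $1$, corresponding to that point $p$ if there is one. If the vertex has no second edge, we first blow up a general point of $E_1$. Let $h(x)$ be defined like $b_1(x)$, but omitting the branch through $e'$. At the times in question, $h$ is affine with integer slope.

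Identify the planes of $e$ and $e'$ by $(z_1,z_2)\mapsto(z_1,h(z_1)-z_2)$. This map preserves area and lattice length. The two arcs, joined by a vertical segment of length $\nu(\{1\})$, form one convex curve. The far boundary of the plane of $e'$ becomes the line of $\ell$. Slopes just outside the quadrant become valuations in the cone of $e'$.

We now repeat the proofs of Lemmas \ref{raise} and \ref{cut}(2) with $e\cup e'$ in place of $e$. The vertex $1$ and its remaining branches contribute $-\sum d_p\le0$ to the derivative of $\Lambda$. For $\tau\notin f(Q)$ and small $\epsilon$, nothing changes. For $\tau\in f(Q)$ and small $\epsilon$, the remaining branches keep their support and stay inactive, so the above description applies to $\tilde u$ as well. The increase of $\Lambda$ is $O(\epsilon)$ uniformly in $\tau$ and $n$, because $\tilde u_\tau^n\le u_{\tau-C\epsilon}$. Dominated convergence gives \eqref{fut}.

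\emph{Step 2: modifications inside $Q$.} Let $f'$ be locally convex on $\Delta$, with slopes in $\R_+^2$ and the same zero set as $f$. Suppose that $f'=f$ outside $Q$ and on the two chords, and that $f'-f$ has one sign. Extend $f'$ to be constant on the half-lines beyond $\partial_1$ and $\partial_2$. It is then convex, and its sublevel sets define functions $u'_\tau$ on $e$.

The value $u'_\tau(k)$ differs from $u_\tau(k)$ only while $\gamma_\tau$ ends on $Q\cap\partial_k$. At these times $u_\tau=U^{u_\tau(k)}$ on $T\cap\Gamma_k$, and we replace it there by $U^{u'_\tau(k)}$. The result is convex in $\tau$. Indeed, it is unchanged at the two ends of this time interval, and outside the interval $u_\tau\ge U^{u'_\tau(k)}$. The masses at the adjacent vertices where $u'$ vanishes are concave in $\tau$, so they remain nonnegative. Thus $u'$ is a path. Lemma \ref{chi} and \eqref{swept} give
\begin{equation}\label{exact}
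\cF(u')=\int_Q(f'-f)\,d\sigma-s\int_Q(f'-f)\,dz .
\end{equation}

Let $l_1,l_2$ be the affine functions whose cells are the two chords, and take $f'=\max(l_1,l_2,f-\epsilon)$ on $Q$. Letting $\epsilon\to0$ in \eqref{exact} gives $\sigma(Q)\le s|Q|$. Every affine function becomes positive on $Q$ after adding a constant. Together with Step 1, this shows that
\[
\int_Ql\,d\sigma=s\int_Ql\,dz\qquad\text{for all affine }l .
\]

\emph{Step 3: the shape of $Q$.} Taking $l$ to vanish on $\ell$, we see that $\ell'$ is not a point. The centroid of $Q$ lies on the segment joining the midpoints of $\ell$ and $\ell'$. Suppose that these sides are not parallel. In suitable affine coordinates they are $[a,1]\times\{0\}$ and $\{0\}\times[b,1]$, with $0\le a,b<1$. The condition on the centroid then reduces to $(1-a)(1-b)(1-ab)=0$, which is false.

So the sides are parallel, and $\sigma$ has the same density on both. If their lengths are $a$ and $b$, the barycentres of $\sigma$ and of $Q$ lie at relative heights $b/(a+b)$ and $(a+2b)/(3a+3b)$. Hence $a=b$.
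\end{proof}

The next result says that, within an epoch, the active set cannot enter a branch of the forest and then leave it.

\begin{prop}\label{return}
Let $y\in T$, and let $T'$ be a component of $T\setminus\{y\}$ that meets finitely many edges. If $T'$ has no active point at two times of an epoch, then it has none in between.
\end{prop}
\begin{proof}
Suppose otherwise, and direct the edges away from $y$. Choose an outermost edge $e$, with outer vertex $1$, such that $T'\cap(e^\circ\cup\{1\})$ contains an active point at some intermediate time. There are then no active points of $T$ beyond the vertex $1$ at these times, and the first end of $\gamma_\tau$ moves along one line.

Choose $y'\in T'\cap e^\circ$ such that $(y',1]$ contains an active point at some intermediate time. Only countably many cells have positive area, so we can also require that no cell $K_{wy'}$, $w>0$, has positive area. The face of $N(u_\tau)$ with normal $y'$ contains the first end of $\gamma_\tau$ exactly when $(y',1]$ has no active point. Let $(\tau_1,\tau_2)$ be a maximal interval on which it does not. Let $\ell$ be the segment traced by the first end during $[\tau_1,\tau_2]$, with endpoints $z^1$ and $z^2$.

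Each of these faces lies in a cell $K_{wy'}$, which is a point or a segment. Such a segment cannot cross the level $\tau_j$, since it would then contain $z^j$ in its interior and lie along $\ell$. By Lemma \ref{cut}(1), its endpoints at times in $(\tau_1,\tau_2)$ are second ends of the $\gamma_\tau$, and they all lie on one good segment. So these cells form a chord starting at $z^1$, then a possibly degenerate segment $\ell'$, and then a chord ending at $z^2$. If points of $\ell'$ accumulate at the time $\tau_j$, the corresponding chord is the face at that time. By Lemma \ref{cut}(1) again, $\ell$ is good.

Lemma \ref{quad} shows that the enclosed region $Q$ is a parallelogram. The function $\langle y',z\rangle=u_{f(z)}(y')$ is monotone along its three sides other than $\ell$. The two chords are traversed in opposite directions, so both are orthogonal to $y'$.

Now repeat the construction inside $(\tau_1,\tau_2)$, with a point $y''$ slightly beyond $y'$. This gives a chord in $Q$ orthogonal to $y''$. Together with a chord of $Q$, it bounds a region that contradicts Lemma \ref{quad}.
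\end{proof}

\section{Rule Out Infinitely Many Valuations}
In this section we prove Theorem \ref{main}. We first show that the forest is finite. We then treat the time $\tau=0$, and finally we count the cells.

\begin{prop}\label{finite}
There are only finitely many pages.
\end{prop}
\begin{proof}
Suppose that infinitely many pages are attached to $E$. In the plane of a page, let $1$ be the leaf and let $2$ be $E$. Put $\theta(z)=z_1$ if the leaf is a fibre $F$, and $\theta(z)=z_1-z_2$ otherwise. The maximum of $\theta$ on the arc at time $\tau$ is $\theta(c_2)=\theta_p(\tau)$. By Proposition \ref{pages}, some cell has an extreme point $z$ with $\theta(z)>1/(2s)$. By Lemma \ref{cut}(1), either $f(z)=0$ or $z\in\supp\sigma$.

The following cases occur for only finitely many pages.
\begin{itemize}
\item $f(z)=0$. Then $\theta_p(0)>1/(2s)$, and \eqref{width} applies.
\item $z_2=0$. Then $\theta_p>1/(2s)$ at the first time when $u_\tau(E)=0$, and \eqref{width} applies again.
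\item $z$ is the first end of its level curve. Then $\theta(z)=0$ for an exceptional leaf, because $b_1(x)=x$. For a fibre $\theta(z)\le u_0(F)$, and these numbers are summable.
\end{itemize}
For every other page we have $z\in\partial_2$. So at the time $\tau_p=f(z)$ the side of $E$ is free, and the page $p$ contains all the active points of the component $T$ of $E$.

If $\cC$ is infinite, the times $\tau_p$ are bounded away from zero, since for small $\tau$ two fixed pages have positive width. In either case $T$ changes only finitely often in the range of the $\tau_p$. So three of these times lie in one epoch. The page of the middle time contradicts Proposition \ref{return}.
\end{proof}

The path is therefore toroidal on a single pair $(Y,B)$, whose non-exceptional components are the curves of $\cC$. It remains toroidal on any larger pair.

\begin{lemma}\label{top}
Either $\Psi(u_\tau)\to0$ as $\tau\to0$, or there are a larger pair whose graph is a forest and a ceiling $u^+$ on it with the following property: $u^+>u_0$ in the interior of every edge on which $u_0\not\equiv0$.
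\end{lemma}
\begin{proof}
The limit of $\Psi(u_\tau)$ is $P_0\cdot(K_Y+B)+\frac s2P_0^2$, and it is nonpositive by Lemma \ref{zero}. Suppose that it is negative. Then $P_0\cdot(K_Y+B)=-c<0$.

Assume first that $P_0^2>0$. Given a small $\epsilon>0$, blow up nodes to obtain a model $Y'$ on which the trace of $u_0$ is within $\epsilon/2$ of $u_0$ on $\Gamma$. Take the Zariski decomposition $P_{0,Y'}-\epsilon B=P^++N$. It gives an admissible divisor $u^+\ge u_0+\epsilon B/2$. We have $(P^+)^2\ge(P_0-\epsilon B)^2$, so $P^+\to P_0$ as $\epsilon\to0$, by the Hodge index theorem. Let $(Y^+,B^+)$ be a log resolution of $B+N$ over $Y'$. Since $P^+\cdot N=0$, for small $\epsilon$ we get
\[
P^+\cdot(K_{Y^+}+B^+)=P^+\cdot(K_Y+B)<0 .
\]
Lemma \ref{forest}(2) shows that the graph of $B^+$ is a forest.

Now assume that $P_0^2=0$. Blow up nodes to obtain models $Y_n$ on which the traces $P_{(n)}$ of $P_0$ satisfy $P_{(n)}^2\le1/n$. Then $-K_{Y_n}\cdot P_{(n)}\ge c$. We use the theorem of Miyaoka and Mori \cite{MM}: if $H$ is ample with $K\cdot H<0$ and $H'$ is nef, then a general point lies on a rational curve $F$ with $H'\cdot F\le4H'\cdot H/(-K\cdot H)$. Take $H$ close to $P_{(n)}$, take $H'=P_{(n)}+L/n$, and take the point very general. We obtain nef curves $F_n$ with $L\cdot F_n\le C$ and $P_0\cdot F_n\le C/n$.

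For $G=F_n+F_m$, the Hodge index theorem gives
\[
G^2\,(P_0\cdot L)\le2(G\cdot P_0)(G\cdot L).
\]
Since $G^2$ is a nonnegative integer, it vanishes for large $m$ and $n$. Hence the $F_n$ are eventually proportional, and $P_0\cdot F_n=0$. So $P_0$ is a positive multiple of a curve $F=F_n$ with $F^2=0$ and $K_{Y_n}\cdot F<0$. This curve is a fibre of a $\PP^1$-fibration, and it meets the reduced preimage of $B$ at most once.

Add to this preimage all the fibres $F'_j$ that contain one of its components. The graph is a forest, and each edge has a vertical vertex. For small $\epsilon$, the divisor $u^+=u_0+\epsilon\sum F'_j$ is the required ceiling.
\end{proof}

We fix this pair and this ceiling. Then \eqref{fut} is available for all cells.

\begin{prop}\label{chords}
For each edge, all but finitely many chords, and all but finitely many cells of positive area, lie in finitely many parallelograms $R$. Each $R$ has two opposite good sides, and $\sigma$ gives them total mass $s|R|$. On $R$, the function $f$ is the sum of an affine function and a bounded convex function $\psi$ which is constant along the direction of the other two sides.
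\end{prop}
\begin{proof}
Divide $\supp\sigma\cap\{f>0\}$ into finitely many points and open segments, dividing $\partial_1$ and $\partial_2$ also at the ends of the epochs. Regard $\gamma_0$ as one more piece. By Lemma \ref{cut}(1), each chord joins two of the pieces. Let $Q$ be the region between two chords that join the same two pieces.

We claim that all slopes in the interior of $Q$ lie in the open quadrant. Suppose that an interior point $z$ has a slope on the ray of the vertex $1$. Then $f$ is constant on the vertical half-line above $z$, and this open half-line meets no cell. So it leaves $Q$ through $\partial_1$, between the endpoints of the two chords. Side $1$ is not free at the time $f(z)$. At the times of the two endpoints, however, $T$ has no active point beyond some $y\in e^\circ$ close to the vertex $1$. This contradicts Proposition \ref{return} and proves the claim.

Thus \eqref{fut} holds for $K=Q$. If one of the two pieces is a point or $\gamma_0$, then $\sigma|_Q$ is carried by one line. An affine function vanishing on that line then violates \eqref{fut}. So both pieces are open segments, and Lemma \ref{quad} shows that all chords joining them are parallel. Let $R$ be the closure of the union of the parallelograms between these chords.

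Along a curve in the interior of $\Delta$, the slopes of $f$ form a connected set. If the curve joins two different cells of positive area, this set contains uncountably many points of the open quadrant. The curve therefore meets a cell of zero area, which is a chord by Lemma \ref{cut}(1). So cells of positive area are separated by chords, and only finitely many lie outside the parallelograms.

The same argument shows that each strip of $R$ containing no chord lies in one cell. Hence $f$ is affine on each segment of $R$ parallel to the chords, and by convexity its derivative in that direction is constant. Finally, if $\psi$ were unbounded, the arcs would cross $R$ for all large $\tau$. This would contradict the integrability of $\Per(u_\tau)$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Necessity follows from Proposition \ref{BJ}. For the converse, assume the condition on finite measures. Then $M\ge0$ on $\cE^1$, by Proposition \ref{BJ}(2) and (3). Suppose that there is no cscK metric. By Proposition \ref{BJ}(4) there is $\phi$ with $M(\phi)=0=\sup\phi$ such that $\MA(\phi)$ is not the Dirac mass at a product valuation. By Proposition \ref{finite}, its slices form a path $u$ on a finite forest. We list the active points of this path, ignoring finitely many times.

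(a) \emph{A point in an open edge.} By Proposition \ref{chords}, it comes from one of the parallelograms $R$, or it is the direction of one of finitely many cells of positive area.

(b) \emph{A vertex $i$ whose component $T$ contains another active point.} Use the edge at $i$ that leads towards that point. The corner $c_i$ is not an end of $\gamma_\tau$, and it is a limit of points of cells. So it lies on one of finitely many chords, polygonal cells, or end sides of the parallelograms. The function $f$ is affine on each of these sets. Hence at these times $u_\tau(i)$ agrees with one of finitely many affine functions of $\tau$.

(c) \emph{A vertex $i$ which is the only active point of $T$.} By Proposition \ref{return}, these times form an interval $J$ in each epoch. On $J$, the restriction $u_\tau|_T$ is an affine function of $x=u_\tau(i)$, and $T$ contributes a quadratic polynomial $\kappa(x)$ to $\Psi$. Write $\tau=\psi(x)$; then $\psi$ is convex. The contribution to $\cF$ is $\int\psi\kappa'\,dx$, plus terms that depend only on the endpoints of $J$.

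Let $h$ have compact support in the interior of the range of $x$, and let $h''$ be a small bounded function times the measure $\psi''$. Both $\psi+h$ and $\psi-h$ define paths, so $\int h\kappa'\,dx=0$. Therefore a second primitive of $\kappa'$, which is a polynomial of degree at most three, agrees with an affine function on $\supp\psi''$. So either $\psi$ is piecewise affine with finitely many pieces, or $\kappa'\equiv0$. In the second case the mass at $i$ is constant on $J$, so $J$ is bounded by the integrability of $\Per(u_\tau)$.

There remain finitely many parallelograms $R$ and intervals $J$ on which $\psi$ may fail to have finitely many affine pieces. Wherever this happens, replace $\psi$ by its linear interpolation at the two endpoints and one interior point. The new $\psi$ has exactly two slopes. As in Step 2 of Lemma \ref{quad}, we obtain a path $u'$. The value of $\cF$ does not change. For $R$ this follows from \eqref{exact} and Proposition \ref{chords}, and for $J$ it follows from $\kappa'\equiv0$. By Lemma \ref{toroidal}, the function $\phi'=\phi_{u'}$ has $M(\phi')=0$.

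There are now finitely many valuations $v_a$ in the cone over $\Gamma$, and numbers $t_a$, such that $u'_\tau(v_a)\ge t_a-\tau$ for all $\tau$. For all but finitely many $\tau$, each active point is proportional to some $v_a$ for which equality holds. By Lemma \ref{dom}, $u'_\tau$ is the least admissible b-divisor satisfying these inequalities. So $\phi'$ is the envelope of the pairs $(v_a,t_a)$, and $\mu=\MA(\phi')$ is a finite measure with $\beta(\mu)=0$.

If no replacement was made, then $\mu=\MA(\phi)$. If one was made, then $\mu$ is not a Dirac mass. Indeed, otherwise $\phi'$ would be the envelope of a single constraint, by Proposition \ref{BJ}(1), whereas $u'$ has two different slopes on $R$ or on $J$. In both cases $\mu$ contradicts our assumption.
\end{proof}

\begin{rmk}
The sign of $s$ is essential in two places. It gives \eqref{neg}, and hence the forest. It also makes the cuts in Lemma \ref{cut} strictly profitable, which prevents creases from meeting in the interior of $\Delta$.
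\end{rmk}

\begin{q}
If $X$ is a del Pezzo surface, can the obstruction always be chosen to come from a test configuration?
\end{q}

\begin{thebibliography}{99}
\bibitem{BlJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{BJ22} S. Boucksom, M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse 31 (2022).
\bibitem{BJ23} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).
\bibitem{BJ25} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint (2025). See also Theorem A of arXiv:2602.10800.
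\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics, I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem{CH} X. Chen, W. He, \emph{The Calabi flow on toric Fano surfaces}, Math. Res. Lett. 17 (2010).
\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).
\bibitem{DL} R. Dervan, E. Legendre, \emph{Valuative stability of polarised varieties}, Math. Ann. 385 (2023).
\bibitem{D02} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem{D09} S. K. Donaldson, \emph{Constant scalar curvature metrics on toric surfaces}, Geom. Funct. Anal. 19 (2009).
\bibitem{FJ} C. Favre, M. Jonsson, \emph{The valuative tree}, Lecture Notes in Math. 1853, Springer, 2004.
\bibitem{Ha} M. Hattori, \emph{A decomposition formula for J-stability and its applications}, arXiv:2103.04603.
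\bibitem{Ka} Y. Kawamata, \emph{Addition formula of logarithmic Kodaira dimensions for morphisms of relative dimension one}, Proc. Int. Symp. Algebraic Geometry (Kyoto, 1977).
\bibitem{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{LWZ} H. Li, B. Wang, K. Zheng, \emph{Calabi flow in the controlled K\"ahler cone}, arXiv:2611.19934.
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).
\bibitem{NC} \emph{Noncollapsed cscK surfaces and K-stability via special test configurations}, arXiv:2612.23416.
\bibitem{RT} J. Ross, R. Thomas, \emph{A study of the Hilbert--Mumford criterion for the stability of projective varieties}, J. Algebraic Geom. 16 (2007).
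\bibitem{RW} J. Ross, D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{Xia} M. Xia, \emph{Pluripotential-theoretic stability thresholds}, Int. Math. Res. Not. (2023).
\bibitem{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\end{thebibliography}
\end{document}
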